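\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tw}{\mathbf{tw}}
\DeclareMathOperator{\obs}{\mathbf{obs}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\sm}{\setminus}
\newenvironment{subproof}{\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}}{\end{proof}}

\title{Tight exponential bounds for the obstructions to treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lagergren showed in 1998 that the minimal forbidden minors for treewidth at most $k$ have size at most doubly exponential in $k^5$ [Upper bounds on the size of obstructions and intertwines. \textit{Journal of Combinatorial Theory, Series B}, 73:7--40, 1998]. Bounds of this kind are among the main applications of linked and lean decompositions. Here we determine the correct order of growth. We prove that the largest minimal forbidden minor for treewidth at most $k$ has $2^{\Theta(k)}$ vertices, and that the number of minimal forbidden minors is $2^{2^{\Theta(k)}}$.
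\end{abstract}

\section{Introduction}

Treewidth measures how closely a graph resembles a tree. A \emph{tree decomposition} of a graph $G$ consists of a tree $T$ and, for each node of $T$, a subset of $V(G)$ called its \emph{bag}, such that:
\begin{enumerate}
\item any two adjacent vertices share a bag; and
\item the nodes whose bags contain a given vertex form a non-empty subtree.
\end{enumerate}
The \emph{treewidth} $\tw(G)$ is the least $k$ for which $G$ has a tree decomposition with bags of size at most $k+1$. An \emph{obstruction} for treewidth $k$ is a graph of treewidth more than $k$ whose proper minors all have treewidth at most $k$. We write $\obs(k)$ for the set of these graphs, up to isomorphism. A graph has treewidth at most $k$ if and only if it has no minor in $\obs(k)$.

The sets $\obs(1)$ and $\obs(2)$ have one member each, and $\obs(3)$ has four~\cite{APC}. Robertson and Seymour~\cite{RS4} proved that $\obs(k)$ is always finite, by an argument that gives no bound. Lagergren made this effective.

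\begin{theorem}[\cite{Lag}]\label{th:lag}
Every graph in $\obs(k)$ has at most $2^{2^{O(k^5)}}$ vertices.
\end{theorem}

The usual tool for such results is a Menger-like property of optimal decompositions, such as the leanness of Thomas~\cite{Tho,BD}. It allows one to contract the part of a graph lying between two nested separations that behave alike. This approach has given obstruction bounds for pathwidth~\cite{Lag}, cutwidth~\cite{GPRTW}, and linear rank-width and matroid pathwidth~\cite{KKKO}. Giannopoulou, Kwon, Raymond, and Thilikos~\cite{GKRT,GKRT2} proved a leanness theorem for tree-cut width and applied it in the same way. For tree-like parameters, the approach bounds the depth of a decomposition, so a further exponential is lost in passing to the size. A different argument gives a single-exponential bound for branchwidth~\cite{GGRW}.

To our knowledge, Theorem~\ref{th:lag} has not been improved, and it was not known whether the obstructions for treewidth have polynomial size. As for their number, the best lower bound we know of is $2^{\Omega(k\log k)}$~\cite{GKS}; see also~\cite{Ram}. Our two main results close both gaps.

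\begin{theorem}\label{th:upper}
Every graph in $\obs(k)$ has at most $2^{160(k+1)}$ vertices.
\end{theorem}

\begin{theorem}\label{th:lower}
Let $k\ge 70$ and $d=\lfloor k/10\rfloor$. Then $\obs(k)$ contains a graph with at least $2^{d-4}$ vertices. In fact it contains at least $2^{2^{d-7}-O(d^2)}$ such graphs.
\end{theorem}

There are at most $2^{n^2}$ graphs on $n$ vertices, so we obtain the following.

\begin{corollary}
The largest graph in $\obs(k)$ has $2^{\Theta(k)}$ vertices, and $|\obs(k)|=2^{2^{\Theta(k)}}$.
\end{corollary}

Exhaustive search therefore lists $\obs(k)$ in time $2^{2^{O(k)}}$, and no algorithm does so in time $2^{2^{o(k)}}$. Also, every graph of treewidth $k$ has a minor of the same treewidth on $2^{O(k)}$ vertices, and exponentially many vertices may be needed. By contrast, $O(k^4)$ vertices suffice if the treewidth may drop by a polylogarithmic factor~\cite{CC}. We have not tried to optimize the constants.

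Several ingredients have precedents. Restricting a decomposition along disjoint paths is the basic step in proofs of leanness~\cite{Tho,BD,GKRT}. Ignoring the cost of pendant parts follows the torso decompositions of Korhonen and Lokshtanov~\cite{KL}. Our firm blocks play a role like that of titanic sets for branchwidth~\cite{RS10}. Lemma~\ref{lem:chain} uses the chain of minimum cuts from treewidth reduction~\cite{MOR} and flow-augmentation~\cite{KKPW}, together with the measure used to count important separators~\cite{CLL}. The lower bound uses three cliques to force exclusive choices, in the spirit of the hardness proof for three-terminal cuts~\cite{DJPSY}.

\section{Preliminaries}

Throughout, $K=k+1$. We write $[n]$ for $\{1,\dots,n\}$, while $[p,q]$ is a real interval.

\paragraph*{Graphs}
Graphs are finite and simple. For a vertex set $D$, the set $N(D)$ consists of the vertices outside $D$ with a neighbor in $D$. A \emph{split} of a graph $H$ is a pair $(A,B)$ with $A\cup B=V(H)$ and no edge between $A\sm B$ and $B\sm A$. Its \emph{separator} is $A\cap B$ and its \emph{order} is $|A\cap B|$.

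A \emph{$K$-decomposition} is a tree decomposition with bags of size at most $K$. We use three standard facts about tree decompositions. Every clique lies in a bag. The nodes whose bags meet a connected set form a subtree. Replacing each vertex by the branch set containing it, if any, gives a tree decomposition of a minor.

Two vertex sets \emph{touch} if they intersect or are joined by an edge. A \emph{bramble} is a family of pairwise touching connected sets, and a \emph{cover} of a bramble is a set meeting all its members.

\begin{theorem}[\cite{ST}]\label{th:bramble}
If $\tw(G)>k$, then $G$ has a bramble with no cover of size at most $K$. For every bramble of $G$, every tree decomposition of $G$ has a bag that covers it.
\end{theorem}

\paragraph*{Networks}
A \emph{network} is a graph $H$ with two vertex sets $L$ and $R$, its \emph{left} and \emph{right ends}, which may intersect. Its \emph{interior} is $V(H)\sm(L\cup R)$. It is a \emph{tube} of $G$ if $H$ is an induced subgraph of $G$ and no interior vertex has a neighbor outside $H$.

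A \emph{separation} of the network is a split $(A,B)$ with $L\subseteq A$ and $R\subseteq B$. We write $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$. Separations form a lattice, with meet $(A\cap A',B\cup B')$ and join $(A\cup A',B\cap B')$, on which the order is submodular.

Let $w(H)$ be the least order of a separation and let $a(H)=|L\cap R|$. By Menger's theorem there are $w(H)$ disjoint paths from $L$ to $R$, each meeting $L$ only in its first vertex and $R$ only in its last. We call such a family a \emph{linkage}. Its one-vertex paths are the vertices of $L\cap R$. A separator of size $w(H)$ consists of one vertex from each of its paths. The network is \emph{linked} if $|L|=|R|=w(H)$.

The \emph{window} between separations $(A_1,B_1)\le(A_2,B_2)$ is the network $H[B_1\cap A_2]$ with ends $A_1\cap B_1$ and $A_2\cap B_2$. Its interior lies in that of $H$, and it is a tube if $H$ is. Every separation $(A,B)$ of the window extends to the separation $(A\cup A_1,B\cup B_2)$ of $H$, which lies between the two given ones. This extension preserves separators and windows. In particular, a window of a window of $H$ is a window of $H$.

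\begin{definition}[layout]
A \emph{layout} of a network assigns to each vertex $v$ a non-empty closed interval $J(v)\subseteq\mathbb R$, such that the intervals of adjacent vertices intersect, those of $L$ are unbounded to the left, and those of $R$ are unbounded to the right. A vertex $v$ is \emph{active} at time $\tau$ if $\tau\in J(v)$ and $J(v)$ is not a single point. The \emph{load} at $\tau$ is the number of active vertices. The \emph{height} $h(H)$ is the least possible maximum load of a layout. The \emph{saving} of $H$ is
\[
\sigma(H)=\min\bigl(|L'|+|R'|-h(H')\bigr),
\]
where $H'$ ranges over the windows of $H$, and $L',R'$ are the ends of $H'$.
\end{definition}

A time $\tau$ is \emph{generic} if it is not an endpoint of any interval. It then defines a separation $s_\tau$, whose sides consist of the vertices whose intervals meet $(-\infty,\tau]$ and $[\tau,\infty)$ respectively. The order of $s_\tau$ is the load at $\tau$.

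To \emph{extend} an interval to the left is to add all smaller reals to it, and similarly to the right. The \emph{trivial layout} gives every vertex the interval $\{0\}$ and then extends those of $L$ to the left and those of $R$ to the right. It shows that $h(H)\le|L\cup R|$, and hence that $\sigma(H)\ge0$. The window between a minimum separation and itself shows that $\sigma(H)\le w(H)$.

\begin{remark}\label{rem:mono}
None of $a$, $w$, and $\sigma$ decreases when a network is replaced by one of its windows.
\end{remark}

\begin{remark}\label{rem:active}
The union of the intervals of a path is an interval. If it is not a single point, then at each of its times some vertex of the path is active. Indeed, the times with this property form a closed set that omits at most finitely many points of the union.
\end{remark}

\begin{lemma}\label{lem:restrict}
Consider a layout of a network $H$, a set $U\subseteq V(H)$, and a family $\PP$ of disjoint paths from $L$ to $R$, each meeting $U$. Discard the vertices outside $U$. For each $P\in\PP$, extend the interval of its first vertex in $U$ to the left, and that of its last vertex in $U$ to the right. Then, at every time, the number of active vertices on each $P\in\PP$ does not increase.
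\end{lemma}

\begin{proof}
Let $f$ be the first vertex of $P$ in $U$. Suppose that $f$ was not active at a time $\tau\le\sup J(f)$. By Remark~\ref{rem:active}, some vertex of $P$ before $f$ was active at $\tau$, and this vertex is discarded. In the same way, the last vertex is compensated by a discarded vertex after it.
\end{proof}

\begin{lemma}\label{lem:saving}
Let $H$ and $H'$ be networks, where $H'$ is an induced subgraph of $H$ and has ends $L',R'$. Suppose that each of $p$ disjoint paths from $L$ to $R$ in $H$ meets $V(H')$ exactly in a subpath from $L'$ to $R'$. Then $\sigma(H')\ge 2p-h(H)$. In particular, if $H$ is linked, then $\sigma(H)=2w(H)-h(H)$.
\end{lemma}

\begin{proof}
Let $H''$ be a window of $H'$, with ends $L'',R''$. For each of the $p$ paths, the first vertex in $H''$ lies in $L''$ and the last lies in $R''$. Apply Lemma~\ref{lem:restrict} to an optimal layout of $H$ and the set $V(H'')$. A further $|L''|+|R''|-2p$ extensions produce a layout of $H''$. Hence $h(H'')\le h(H)+|L''|+|R''|-2p$. For the last statement, take $H'=H$ and note that $H$ is a window of itself.
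\end{proof}

\begin{definition}[marked tube]
A \emph{marked tube} of $G$ consists of a tube $H$, a layout $J$ of $H$, an integer $c\le K$, and a non-empty set $Y\subseteq V(H)$ of \emph{marks}. Each mark $y$ comes with a generic time $\tau_y\in J(y)$ at which the load is at most $c$. The \emph{potential} of the marked tube is
\[
\Phi=24c-12a(H)-w(H)-\sigma(H).
\]
\end{definition}

Since $0\le a(H),\sigma(H)\le w(H)\le c$, we have $0\le\Phi\le24K$.

\section{The proof of Theorem~\ref{th:upper}}

We first show that nested separators of size at most $K$ can cover only $2^{O(k)}$ vertices of an obstruction (Lemma~\ref{lem:tube}). The point is that eleven consecutive pieces of a tube are enough to contradict minimality, unless the potential can be lowered. Each unit of potential therefore costs only a constant factor. We then show that some nested separators cover a $2^{-O(k)}$ fraction of all vertices (Lemmas~\ref{lem:chain} and~\ref{lem:essential}).

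\begin{lemma}\label{lem:tube}
Let $G\in\obs(k)$ and let $\B$ be a bramble of $G$ with no cover of size at most $K$. A marked tube whose interior includes no member of $\B$ has at most $92K\cdot50^{24K}$ marks.
\end{lemma}

\begin{proof}
Among these marked tubes, choose one that maximizes $|Y|/50^{\Phi}$, and write $H,L,R,c,Y,a,w,\sigma$ for its data. It suffices to show that $|Y|\le92K$, so suppose otherwise. Every tube considered below has its interior inside that of $H$. By our choice,
\begin{equation}\label{eq:ext}
\text{if such a tube has potential at most $\Phi-j$, it has at most $|Y|/50^j$ marks.}
\end{equation}
Let $Q=L\cap R$ and fix a linkage $\PP$ of $H$. We proceed through four sublemmas.

\begin{sublemma}\label{sub:blocks}
There are separations $s_0\le\dots\le s_{11}$ of $H$ of order $w$, with separators $Z_0,\dots,Z_{11}$, such that for all $i<j$:
\begin{enumerate}[(i)]
\item the window between $s_i$ and $s_j$ is linked, and is a marked tube with the same $c$ and at least $|Y|/46$ marks;
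\item this window has saving $\sigma$ and height $2w-\sigma$, and $Z_i\cap Z_j=Q$.
\end{enumerate}
\end{sublemma}

\begin{subproof}
Perturb the times $\tau_y$ so that they are distinct. Choose generic times $\theta_0<\dots<\theta_{23}$ such that each $[\theta_{r-1},\theta_r]$ contains the times of at least $\lfloor|Y|/23\rfloor\ge|Y|/46$ marks. Consider the window between $s_{\theta_{r-1}}$ and $s_{\theta_r}$. Extending the intervals of its ends changes no load in $[\theta_{r-1},\theta_r]$, so it is a marked tube with these marks. By Remark~\ref{rem:mono} and~\eqref{eq:ext}, it has a separation of order $w$. For $r=2i+1$, let $s_i$ be the extension of this separation to $H$.

The window between $s_i$ and $s_j$ is linked by subpaths of $\PP$. It contains the marks with times in $[\theta_{2i+1},\theta_{2i+2}]$, and Lemma~\ref{lem:restrict} gives it a layout with no larger loads. This proves (i). Now (ii) follows from Remark~\ref{rem:mono}, \eqref{eq:ext}, and Lemma~\ref{lem:saving}.
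\end{subproof}

For $i\in[11]$, the \emph{block} $H_i$ is the window between $s_{i-1}$ and $s_i$, marked as above. A block $F$ with ends $L_F,R_F$ is \emph{firm} if
\begin{equation}\label{eq:firm}
|A\cap B|+|A\cap B\cap Q|\ \ge\ |A\cap L_F|+|A\cap R_F|
\end{equation}
for every split $(A,B)$ of $F$ such that $B$ contains at least a third of the marks of $F$. In the next two proofs, the word \emph{path} refers to the parts in $F$ of the paths of $\PP$.

\begin{sublemma}\label{sub:firm}
Every block is firm.
\end{sublemma}

\begin{subproof}
Suppose that $(A,B)$ violates~\eqref{eq:firm}. We turn $G[B]$ into a marked tube that contradicts~\eqref{eq:ext}. The set $S=B\cap(A\cup L_F\cup R_F)$ contains every vertex of $B$ with a neighbor in $G-B$, and
\[
|S|=|A\cap B|+(w-|A\cap L_F|)+(w-|A\cap R_F|)-|Q\sm A|<2w-|Q\cap B|.
\]
A \emph{segment} of a path is a maximal subpath inside $B$. Its endvertices lie in $S$. Call a path \emph{regular} if it is a vertex of $Q\cap B$, or if it has exactly one segment and that segment has at least two vertices. Let $d$ be the number of irregular paths. The segments of the regular paths have $2(w-d)-|Q\cap B|$ endvertices in total. Let $X$ consist of the remaining vertices of $S$. Then $|X|<2d$, and in particular $d\ge1$.

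An irregular path with a vertex in $B\sm X$ has a segment with two distinct endvertices, and also a second segment. It thus contains three vertices of $X$. Hence more than $d/3$ irregular paths have no vertex in $B\sm X$. Call them \emph{loose}.

A generic time partitions $X$ into sets $X^-$, $X^0$, $X^+$, of the vertices whose intervals precede, contain, and follow it. At most $2|X|+1\le4d$ partitions arise. So there is a set $Y'\subseteq B$ of at least $|Y|/(46\cdot3\cdot4d)$ marks of $F$ whose times all give the same partition. Fix that partition. Let $g$ loose paths meet $X^0$ and let $t$ loose paths avoid it, so that $g+t>d/3$.

Let $L'$ consist of $X^-\cup X^0$ and the first vertices of the regular segments. Let $R'$ consist of $X^0\cup X^+$ and their last vertices. As $L'\cup R'=S$, these ends make $G[B]$ a tube $H'$. To obtain a layout, apply Lemma~\ref{lem:restrict} to $B$ and the regular paths. Then extend the intervals of $X^-\cup X^0$ to the left and those of $X^0\cup X^+$ to the right.

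Let $y\in Y'$. The last extensions activate nothing new at $\tau_y$. Each of the $t$ loose paths avoiding $X^0$ had an active vertex at $\tau_y$, and this vertex is not in $B$. Thus $H'$ is a marked tube with marks $Y'$ and with $c-t$ in place of $c$. Each vertex of $Q\sm B$ is one of these $t$ paths, and $L'\cap R'$ includes the disjoint sets $Q\cap B$ and $X^0$. Together with Lemma~\ref{lem:saving}, applied to the regular paths, this gives
\[
a(H')\ge a-t+g,\qquad w(H')\ge w-d,\qquad \sigma(H')\ge\sigma-2d.
\]
The potential of $H'$ is therefore at most $\Phi-12(t+g)+3d\le\Phi-d-1$. Since $50^{d+1}>552d$, this contradicts~\eqref{eq:ext}.
\end{subproof}

To \emph{collapse} a block is to delete its interior, identify the two endvertices of each of its paths, and make the resulting $w$ vertices a clique.

\begin{sublemma}\label{sub:collapse}
If a graph contains a block $F$ as a subgraph and has a $K$-decomposition, then it still has one after $F$ is collapsed.
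\end{sublemma}

\begin{subproof}
Assign each mark of $F$ to a node whose bag contains it. Root the tree at a node $r$ such that no component left by deleting $r$ is assigned more than half of the marks. Remove $V(F)$ from all bags. Put the new vertex corresponding to a path $P$ into every bag that contained an endvertex of $P$, and into the bags of all ancestors of these nodes. This is a tree decomposition of the collapsed graph, with the new clique at $r$. We check that no bag has grown.

Let $t\ne r$ be a node. Let $A$ consist of the vertices of $F$ that appeared at $t$ or below it. Let $B$ consist of those that appeared at $t$ or at a node not below it. Then $(A,B)$ is a split whose separator is the set removed from the bag of $t$, and $B$ contains at least half of the marks. The number of vertices added at $t$ is at most $|A\cap L_F|+|A\cap R_F|-|A\cap Q|$. By~\eqref{eq:firm}, this is at most $|A\cap B|$.

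Let $S$ be the set removed from the bag of $r$. Each component of $F-S$ has at most half of the marks, so the components can be put into two groups with at most two thirds of the marks each. This gives a split $(A,B)$ with separator $S$ and at least a third of the marks on each side. Adding~\eqref{eq:firm} for $(A,B)$ and for $(B,A)$, we get
\[
2|S|+2|S\cap Q|\ge 2w+|S\cap L_F|+|S\cap R_F|\ge 2w+2|S\cap Q|.
\]
Hence $|S|\ge w$, as required.
\end{subproof}

We now use the minimality of $G$. The block $H_2$ has more than $2K$ marks, so its interior is not empty. Delete this interior and replace each non-trivial path of $\PP$ through $H_2$ by an edge. The result is a proper minor of $G$, so it has a $K$-decomposition. Next collapse $H_1,H_3,\dots,H_{11}$, which pairwise share only $Q$. By Sublemma~\ref{sub:collapse}, the resulting graph $\Gamma$ has a $K$-decomposition.

Let $X_0,\dots,X_5$ be the six new cliques, in order. The paths of $\PP$ give disjoint paths of $\Gamma$ from $X_0$ to $X_5$. Apart from the vertices of $Q$, each of them visits the six cliques in order, at six distinct vertices. The block $H_6$ is a subgraph of $\Gamma$, with ends $X_2$ and $X_3$.

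Let $H^*$ be the window between $s_0$ and $s_{11}$, and let $O$ be the set of vertices of $G$ outside its interior. Identifying $X_0$ with $Z_0$ and $X_5$ with $Z_{11}$, we view $G[O]$ as a subgraph of $\Gamma$. The vertices of $\Gamma-O$ are called \emph{inner}.

In the decomposition of $\Gamma$, let $t_1\dots t_m$ be a path with bags $W_1\supseteq X_0$, $W_2,\dots,W_m\supseteq X_5$. All these bags include $Q$. Let $\varphi(i)$ be the number of inner vertices in $W_i$. We aim to put $H^*$ back at one node of this path.

\begin{sublemma}\label{sub:insert}
There are $p\in[m]$ and a layout $J^*$ of $H^*$ such that:
\begin{enumerate}[(i)]
\item $\varphi(i)\ge|X_0\sm W_i|$ for $i<p$, and $\varphi(i)\ge|X_5\sm W_i|$ for $i>p$;
\item at every time, the union of $W_p\cap O$ with the set of vertices active in $J^*$ has size at most $K$.
\end{enumerate}
\end{sublemma}

\begin{subproof}
Say that a node \emph{projects} to $i$ if $t_i$ is the node of the path closest to it. We define a layout $J$ of $\Gamma$ with ends $X_0,X_5$. A vertex that appears on the path exactly in $W_i,\dots,W_j$ gets $[i-\frac13,j+\frac13]$. For any other vertex, all nodes containing it project to the same $i$, and it gets $\{i\}$. Finally, extend the intervals of the ends. The active set at time $i\in[m]$ is $W_i$. At any other time it is a subset of $W_i$ for the nearest $i\in[m]$.

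For $j\in[4]$, let a node whose bag includes $X_j$ project to $\tau_j$. Then $\tau_j\in J(v)$ for all $v\in X_j$. Let $i\le\tau_j$ and $\ell\in X_0\sm W_i$. By Remark~\ref{rem:active}, the path from $\ell$ to $X_j$ has a vertex in $W_i$, and this vertex is inner. The same reasoning applies to $X_5$ when $i\ge\tau_j$. So (i) holds whenever $\min_j\tau_j\le p\le\max_j\tau_j$.

\smallskip\noindent\textit{First case:} $\tau_{j+1}\le\tau_j$ for some $j\in[3]$. Let $p=\tau_j$. Each non-trivial path meets $W_p$ both between $X_0$ and $X_j$ and between $X_{j+1}$ and $X_5$. Hence $\varphi(p)\ge|(X_0\cup X_5)\sm W_p|$, and the trivial layout of $H^*$ satisfies (ii).

\smallskip\noindent\textit{Second case:} $\tau_1<\tau_2<\tau_3<\tau_4$. Choose an integer $p\in[\tau_2,\tau_3]$ maximizing $\varphi(p)$. We lay out $H_6$ by applying the map $\tau\mapsto\max(\tau_2,\min(\tau,\tau_3))$ to its intervals, and then extending those of $X_2$ to the left and those of $X_3$ to the right. The maximum load is attained in $[\tau_2,\tau_3]$.

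In this range, a vertex that is now active was already active in $J$, with two exceptions. The first is a vertex $x\in X_2$ with $J(x)=\{\tau_2\}$, at time $\tau_2$. As $\tau_1<\tau_2$, Remark~\ref{rem:active} gives a vertex on the path from $X_1$ to $x$ that is active at $\tau_2$ in $J$. This vertex is inner and lies outside $H_6$, so it compensates for $x$. The second exception is the symmetric one at $X_3$, and is handled using $X_4$.

All vertices of $H_6-Q$ are inner, so $h(H_6)\le|Q|+\varphi(p)$. By Sublemma~\ref{sub:blocks}, $h(H^*)=h(H_6)$. The vertices of $Q$ lie in $W_p\cap O$ and are always active. Hence an optimal layout of $H^*$ satisfies (ii).
\end{subproof}

We can now build a tree decomposition of $G$. Remove the inner vertices from all bags of the decomposition of $\Gamma$. Add $X_0$ to the bag of $t_i$ for $i<p$, and add $X_5$ for $i>p$. Take a non-empty finite increasing sequence of times that includes all endpoints of $J^*$. Replace $t_p$ by a path with one node for each time $\theta$ in this sequence. Its bag $S_\theta$ is the union of $W_p\cap O$ and the set of vertices active at $\theta$ in $J^*$. Attach $t_{p-1}$, if it exists, to the first new node, and the other former neighbors of $t_p$ to the last. By Sublemma~\ref{sub:insert}, all bags so far have size at most $K$. Finally, attach to the node of $\theta$ a leaf with bag $S_\theta\cup D_\theta$, where $D_\theta=\{v: J^*(v)=\{\theta\}\}$.

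Every edge of $G$ lies in $G[O]$ or in $H^*$, and hence in a bag. A vertex of $X_0$ appears at $t_1,\dots,t_{p-1}$ and on an initial part of the new path, which is the whole new path if the vertex was in $W_p$. Its nodes therefore form a subtree. The same holds for $X_5$ by symmetry, and for the other vertices by construction. So this is a tree decomposition of $G$.

By Theorem~\ref{th:bramble}, some bag covers $\B$, and it must be of the form $S_\theta\cup D_\theta$. But $N(D_\theta)\subseteq S_\theta$, and $D_\theta$ lies in the interior of $H$, so it includes no member of $\B$. Every member meeting $D_\theta$ thus meets $S_\theta$. Hence $S_\theta$ is a cover of size at most $K$, a contradiction.
\end{proof}

It remains to find a tube with many marks. A vertex $v$ of a network is \emph{$b$-essential} if there are a separation of order at most $b$ and a path from $L$ to $R$ that meets its separator exactly in $v$. A \emph{chain} is a totally ordered set of separations. It \emph{visits} the vertices of their separators.

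\begin{lemma}\label{lem:chain}
Let $I$ be a set of $b$-essential vertices of a network $H$, and let $\mu=2b-w(H)$. Some chain of separations of order at most $b$ visits at least $|I|/162^{\mu}$ vertices of $I$.
\end{lemma}

\begin{proof}
Let $w=w(H)$ and $V=V(H)$. We may assume that $I\neq\emptyset$, so $1\le w\le b$ and $\mu\ge1$. We use induction on $\mu$.

Take a maximal chain $s_1<\dots<s_m$ of separations of order $w$, and set $s_0=(L,V)$ and $s_{m+1}=(V,R)$. Write $s_i=(A_i,B_i)$, $Z_i=A_i\cap B_i$, and $U_i=B_i\cap A_{i+1}$. Each vertex outside $Z_1\cup\dots\cup Z_m$ lies in exactly one of $U_0,\dots,U_m$. Let $I_i$ be the set of such vertices in $I\cap U_i$.

The \emph{projection} $s\mapsto(s\vee s_i)\wedge s_{i+1}$ is monotone and keeps in the separator every vertex of $U_i$ that was there. By submodularity, it does not increase the order. Chains for the different sets $I_i$ can thus be projected and concatenated with $s_1,\dots,s_m$. It therefore suffices to prove the lemma for a single non-empty set $I_i$.

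Fix a linkage. Each of its paths $P$ has one vertex $z_P$ in $Z_i$ and one vertex $z'_P$ in $Z_{i+1}$, and meets $U_i$ exactly in the subpath between them. Let $Z$ be the set of all $z_P$ and $z'_P$. It contains every vertex of $U_i$ with a neighbor outside $U_i$.

For $v\in I_i$, fix a separation $(A^v,B^v)$ showing that $v$ is $b$-essential. The \emph{position} of a vertex for $v$ is \emph{left}, \emph{cut}, or \emph{right} as it lies in $A^v\sm B^v$, $A^v\cap B^v$, or $B^v\sm A^v$. A path $P$ is \emph{one-sided} for $v$ if $z_P$ and $z'_P$ are both left or both right.

\smallskip\noindent\textit{First case:} at least half of the vertices of $I_i$ have at most $w/2$ one-sided paths. Then some path $P$ fails to be one-sided for at least $|I_i|/4$ vertices. There are four ways to fail: $z_P$ is cut, $z'_P$ is cut, or they are on opposite sides in one of two orders. One of these holds throughout a set $I'\subseteq I_i$ with $|I'|\ge|I_i|/16$.

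Suppose that a vertex $z$ is cut for all $v\in I'$. If $I'=\{z\}$, one separation suffices. Otherwise, the vertices of $I'\sm\{z\}$ are $(b-1)$-essential in $H-z$, and $w(H-z)\ge w-1$. Thus $\mu$ decreases. We apply induction and add $z$ to both sides of every separation obtained.

Suppose instead that $\{z_P,z'_P\}=\{y,y'\}$, where $y$ is left and $y'$ is right for all $v\in I'$. Add $y$ and its neighbors to $L$, and add $y'$ and its neighbors to $R$. The vertices of $I'$ remain $b$-essential, and separations of the new network are separations of $H$. We claim that none of them has order $w$, so that $\mu$ decreases and induction applies. If $(A,B)$ had order $w$, then $y\notin B$, as otherwise $(A,B\sm\{y\})$ would be a separation of $H$ of smaller order. Likewise $y'\notin A$. So $A\cap B$ would contain a vertex of $P$ strictly between $z_P$ and $z'_P$. The projection of $(A,B)$ would then have order $w$ and lie strictly between $s_i$ and $s_{i+1}$, contrary to maximality.

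\smallskip\noindent\textit{Second case:} more than half of the vertices of $I_i$ have more than $w/2$ one-sided paths. Among them is a set $I'$ of at least $|I_i|/(2\cdot9^w)$ vertices that agree on the positions of all vertices of $Z$. They have the same $d>w/2$ one-sided paths, and $2\cdot9^w\le162^d$.

Choose $u\in I'$ minimizing $o=|(A^u\cap B^u)\sm U_i|$. Each one-sided path has a cut vertex outside $U_i$, so $o\ge d$. Let $H'$ be the network $H[U_i]$ with ends
\[
L'=(L\cap U_i)\cup(Z\cap A^u),\qquad R'=(R\cap U_i)\cup(Z\cap B^u).
\]
The paths that are not one-sided show that $w(H')\ge w-d$.

For $v\in I'$, the separation $(A^v,B^v)$ restricts to a separation of $H'$ of order at most $b-o$. Take a path from $L$ to $R$ meeting $A^v\cap B^v$ only in $v$. Its maximal subpath through $v$ inside $U_i$ starts in $L'$ and ends in $R'$. So $v$ is $(b-o)$-essential in $H'$. Since $2(b-o)-w(H')\le\mu-d$, induction gives a chain of $H'$ that visits at least $|I'|/162^{\mu-d}\ge|I_i|/162^\mu$ vertices of $I'$.

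Replace each member $(A,B)$ of this chain by $(A\cup(A^u\sm U_i),\,B\cup(B^u\sm U_i))$. By the definition of $L'$ and $R'$, this is a separation of $H$. Its order is at most $(b-o)+o=b$.
\end{proof}

\begin{lemma}\label{lem:essential}
Every $G\in\obs(k)$ has a set $W$ of $K+1$ vertices with the following property. For each vertex $v\notin W$ there are $s,t\in W$ such that $v$ is $K$-essential in the network $G$ with ends $\{s\},\{t\}$.
\end{lemma}

\begin{proof}
Let $\B$ be a bramble with no cover of size at most $K$. For a vertex $v$, add $v$ to all bags of a $K$-decomposition of $G-v$. Some bag $W_v$ covers $\B$, so $|W_v|=K+1$. For each $y\in W_v$, some member of $\B$ meets $W_v$ only in $y$. Moreover, no component $C$ of $G-W_v$ has $N(C)=W_v$. Otherwise, making $W_v$ a clique would create a complete minor on $K+2$ vertices in a graph with a $(K+1)$-decomposition.

Let $W$ be any one of these covers, and let $v\notin W$. A member of $\B$ that meets $W_v$ only in $v$ contains some $s\in W$. Then $s$ lies in a component $C$ of $G-W_v$ with $v\in N(C)$. Choose $y\in W_v\sm N(C)$, and let $X$ be the component of $G-(W_v\sm\{y\})$ containing $y$. It is disjoint from $C$. It includes a member of $\B$, and hence contains some $t\in W$.

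Every member of $\B$ that avoids $N(X)$ lies in $X$, since it touches $X$, and so it contains $y$. Thus $N(X)\cup\{y\}$ is a cover. This forces $N(X)=W_v\sm\{y\}$, a set that contains $v$. The separation $(V(G)\sm X,X\cup N(X))$, together with a path from $s$ through $C$, $v$, and $X$ to $t$, shows that $v$ is $K$-essential.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Let $G\in\obs(k)$ have $n>K+1$ vertices, and let $\B$ be a bramble with no cover of size at most $K$. By Lemmas~\ref{lem:chain} and~\ref{lem:essential}, for a suitable choice of ends there is a chain of separations of $G$, of order at most $K$, that visits at least
\[
N=\frac{n-K-1}{(K+1)^2\,162^{2K}}
\]
vertices. Choose a member $(A,B)$ such that the part of the chain up to it and the part from it onward each visit at least $N/2$ vertices. The sets $A\sm B$ and $B\sm A$ do not touch, so one of them includes no member of $\B$. Keep the corresponding part $(A_1,B_1)\le\dots\le(A_m,B_m)$. The window between its first and last members is a tube whose interior includes no member of $\B$.

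Number the following sets from $0$ to $m$:
\[
A_1\cap B_1,\quad B_1\cap A_2,\quad\dots,\quad B_{m-1}\cap A_m,\quad A_m\cap B_m.
\]
Give each vertex of the window the smallest interval containing the numbers of the sets it belongs to, and extend the intervals of the ends. This is a layout, and its active set at the generic time $i-\frac12$ is $A_i\cap B_i$. We thus have a marked tube with $c=K$ and at least $N/2$ marks. Lemma~\ref{lem:tube} gives
\[
n\le K+1+184K(K+1)^2\cdot162^{2K}\cdot50^{24K}\le2^{160K}.\qedhere
\]
\end{proof}

\section{The proof of Theorem~\ref{th:lower}}

We first treat the case $k=10d$ with $d\ge7$, so that $K=10d+1$. The graph below has three large cliques. They force some bag to select a vector $x\in\{0,1\}^d$, using all but one of its $K$ places. The spare place is enough to follow the branch of a binary tree described by $x$, but not to cut it. Since any $x$ may be selected, all branches are needed.

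A \emph{query tree} is a complete binary tree of depth $d$, with the root at depth $0$, in which every internal node has an index in $[d]$ and no index is repeated on a root-to-leaf path. The children of a node with index $i$ have \emph{labels} $(i,0)$ and $(i,1)$. The \emph{branch} of $x\in\{0,1\}^d$ is the root-to-leaf path whose labels are the pairs $(i,x_i)$.

\begin{definition}[graph of a query tree]
The vertex set of $G$ is the disjoint union of a set $B_v$ of size $2$ for each node $v$ and, for each $(i,c)\in[d]\times\{0,1\}$, of sets $Z_{i,c}$, $P_{i,c}$, $Q_{i,c}$ of sizes $2$, $2$, $4$. Let $Z=\bigcup_{i,c}Z_{i,c}$. The edges are as follows:
\begin{enumerate}
\item the sets $L_0=Z\cup\bigcup_iQ_{i,0}$, $L_1=Z\cup\bigcup_iQ_{i,1}$, and $R=B_{\rm root}\cup\bigcup_{i,c}P_{i,c}$ are cliques;
\item $Q_{i,0}$ is completely joined to $Q_{i,1}$, and $P_{i,c}$ is completely joined to $Q_{i,c}\cup Z_{i,c}$;
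\item if $v$ has parent $u$ and label $(i,c)$, then $B_u\cup B_v$ is a clique, and a perfect matching joins $B_v$ to $Z_{i,c}$.
\end{enumerate}
For $x\in\{0,1\}^d$, let $S_x=Z\cup\bigcup_i(Q_{i,x_i}\cup P_{i,1-x_i})$. This set has size $K-1$.
\end{definition}

\begin{lemma}\label{lem:large}
$\tw(G)>k$.
\end{lemma}

\begin{proof}
Suppose that $G$ has a $K$-decomposition. Take three nodes whose bags include $L_0$, $L_1$, and $R$. Let $\Omega$ be the bag of their median, the node common to the three paths between them. Then $\Omega$ includes $Z=L_0\cap L_1$, and it meets every edge that joins two of the three cliques. So for each $i$ it includes one of
\[
Q_{i,0}\cup P_{i,1},\qquad Q_{i,1}\cup P_{i,0},\qquad Q_{i,0}\cup Q_{i,1},
\]
which have sizes $6$, $6$, and $8$. As $|\Omega|\le10d+1$, the third option never occurs. Hence $\Omega\supseteq S_x$ for some $x$, and we may make $S_x$ a clique without changing the decomposition.

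Partition the union of the sets $P_{i,x_i}$ and the sets $B_v$ on the branch of $x$ into two parts, each with one vertex from each of these sets. Both parts are connected. They are adjacent to each other and to every vertex of $S_x$ outside the sets $Z_{i,1-x_i}$. For each $i$, some node on the branch has a child $v'$ with label $(i,1-x_i)$. Contract the matching between $B_{v'}$ and $Z_{i,1-x_i}$. Now both parts are adjacent to all of $S_x$. We obtain a complete minor on $K+1$ vertices, a contradiction.
\end{proof}

Call $x$ \emph{balanced} if it has at least two zeros and two ones. Every node of depth at most $d-4$ lies on the branch of a balanced vector. Let $D_v$ be the union of the sets $B_u$ over the proper descendants $u$ of $v$. Given $x$ and a node $v$ on its branch, let $A_v$ be the union of all $P_{i,x_i}$ and of the sets $B_u$ over the proper ancestors $u$ of $v$. Set
\[
E_v=A_v\cup B_v\cup D_v.
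\]
We have $N(E_{\rm root})=S_x$. Suppose that $v$ has parent $u$, and that its sibling $v'$ has label $(i,c)$. As $c\ne x_i$ and indices are not repeated, the only edges between $Z_{i,c}$ and $E_u$ are those of the matching with $B_{v'}$. It follows that
\begin{equation}\label{eq:slide}
N(E_v)=(N(E_u)\sm Z_{i,c})\cup B_{v'}.
\end{equation}
In particular, $|N(E_v)|=K-1$ along the whole branch.

\begin{lemma}\label{lem:tight}
Let $v$ be a node of depth at most $d-4$.
\begin{enumerate}[(i)]
\item Let $v$ lie on the branch of a balanced $x$, and let $u$ be $v$ or its parent. Then $G$ has a tree decomposition whose only bag of size more than $K$ is $N(E_v)\cup B_u$, which has size $K+1$.
\item Let $v$ have parent $u$, and let $y\in B_v$. Deleting the edge from $y$ to $Z$ leaves a graph of treewidth at most $k$. So does deleting both edges from $y$ to $B_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
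Call a set $D$ \emph{good} if $G[D\cup N(D)]$ has a $K$-decomposition with $N(D)$ inside a bag. Suppose that $X\subseteq D$, that $|N(D)|+|X|\le K$, and that $D\sm X$ is a union of pairwise non-touching good sets. Then $D$ is good, as their decompositions can be attached to the bag $N(D)\cup X$. We call this step \emph{removing} $X$. For balanced $x$, the following sets are good.
\begin{itemize}
\item $C_c=\bigcup_{i:\,x_i\ne c}Q_{i,c}$, for $c\in\{0,1\}$. A union of $r$ of these sets, with $1\le r\le d-2$, has $8d+2r\le K-5$ neighbors. So the sets can be removed one at a time.
\item $D_u$, for every node $u$. Its neighbors lie in $Z\cup B_u$, so we remove the sets of both children and use induction. If $u$ is not the root and $B'\subseteq B_u$, then $D_u\cup B'$ is good too, by removing $B'$.
\item $A_u$, for $u$ of depth $j\le d-4$ on the branch of $x$. Remove the sets $P_{i,x_i}$ one at a time. While $r$ of them remain, the numbers of neighbors in the sets of types $P$, $Q$, $Z$, and $B$ are at most $4d-2r$, $4r$, $2d$, and $2j+2$. The total is at most $6d+2r+2j+2\le K-2$. When $r=0$, the last $2j$ vertices can be removed at once.
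\end{itemize}

We claim that $G-E_v$ has a $K$-decomposition with $N(E_v)$ inside a bag, for each $v$ on the branch of $x$. For the root, $G-S_x$ consists of the pairwise non-touching sets $C_0$, $C_1$, and $E_{\rm root}$. We attach the decompositions for $C_0$ and $C_1$ to the bag $S_x$. Now pass from $u$ to its child $v$, with sibling $v'$. Write $B_{v'}=\{p,q\}$ and let $z$ be the neighbor of $p$ in $Z$. To a bag including $N(E_u)$, append in order the two bags
\[
N(E_u)\cup\{p\}\quad\text{and}\quad (N(E_u)\sm\{z\})\cup\{p,q\},
\]
both of size $K$. The second includes $N(D_{v'})$, so the decomposition for $D_{v'}$ can be attached to it. By~\eqref{eq:slide} it also includes $N(E_v)$. This proves the claim.

For (i), attach the bag $N(E_v)\cup B_u$. What remains of $E_v$ is a union of two non-touching good sets. They are $A_v$ and $D_v$ if $u=v$, and $A_u$ and $B_v\cup D_v$ otherwise.

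For the first part of (ii), choose a balanced $x$ whose branch contains the sibling of $v$. After the deletion, $E_u$ has only $K-2$ neighbors, so removing $B_u$ shows that it is good. For the second part, choose a balanced $x$ whose branch contains $v$, and remove from $E_v$ the vertex of $B_v\sm\{y\}$. After the deletion, the remaining sets $A_v$ and $D_v\cup\{y\}$ do not touch, so $E_v$ is good. In both cases the claim completes a $K$-decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $k=10d$. By Lemma~\ref{lem:large}, $G$ has a minor $H\in\obs(k)$. Fix its branch sets. Call the sets $N(E_v)\cup B_u$ of Lemma~\ref{lem:tight}(i) \emph{critical}. Since $H$ has no $K$-decomposition,
\begin{equation}\label{eq:distinct}
\text{the vertices of a critical set lie in $K+1$ distinct branch sets.}
\end{equation}

Let $v$ have depth between $1$ and $d-5$, and let $y\in B_v$. Every neighbor of $y$ lies in a critical set together with $y$. For the neighbors in $B_v$ and in $Z$, use $N(E_v)\cup B_v$. For those in the set $B_u$ of the parent, use $N(E_{v'})\cup B_u$, where $v'$ is the sibling of $v$. The same choice one level lower handles the children of $v$. By~\eqref{eq:distinct}, $\{y\}$ is therefore a branch set. Hence
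\[
|V(H)|\ge2(2^{d-4}-2)\ge2^{d-4}.
\]

To count obstructions, we recover most of the query tree from $H$. The vertices of $Z\cup B_{\rm root}$ lie in distinct branch sets by~\eqref{eq:distinct}. Suppose we are told which vertices of $H$ represent them, and which represent the four vertices at depth $1$. By Lemma~\ref{lem:tight}(ii), each $y$ as above is adjacent in $H$ to the representative of its neighbor in $Z$, and to the representative of some vertex in its parent's set.

Let $v$ have depth between $1$ and $d-6$. Then each vertex of $B_v$ is adjacent to exactly one representative of $Z$, which reveals the label of $v$. Moreover, the neighbors of $B_v$ in $H$, other than the representatives of $Z$ and of the parent's set, are exactly the four vertices of the children of $v$. Working downward, we recover all labels up to depth $d-6$, and so all indices up to depth $d-7$.

There are at least $2^{2^{d-7}}$ ways to choose these indices, since each node of depth $d-7$ has seven options. For a given $H$, the information we were told takes at most $|V(G)|^{4d+6}=2^{O(d^2)}$ values. So at least $2^{2^{d-7}-O(d^2)}$ non-isomorphic graphs $H$ occur.

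Finally, let $k=10d+r$ with $0<r<10$. Add to $G$ a set of $r$ vertices adjacent to all other vertices. This raises the treewidth by $r$. Lemma~\ref{lem:tight} remains true when the new vertices are added to every bag, and thus to every critical set. The argument above applies once we are also told their $r$ representatives.
\end{proof}

\end{document}
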